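\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{notn}{Notation}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wo}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}
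\numberwithin{equation}{section}

\begin{document}

\title{Prime ideals in mod-$p$ Iwasawa algebras of\\ Chevalley groups over $\FF_q[[t]]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an open subgroup of a simple, simply connected Chevalley group over $\FF_q[[t]]$, such as $SL_n(\FF_q[[t]])$, and let $kG$ be its completed group ring over a finite field of the same characteristic $p$. Excluding some cases with $p\leq 3$, we determine all closed prime ideals of $kG$. The minimal ones are centrally generated. The others are annihilators of twisted tensor products of highest weight modules, and come from primes of commutative power series rings. If $G$ has trivial centre, then $kG$ is prime, and its quotient by any non-zero closed ideal satisfies a polynomial identity.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $k$ be a finite field of characteristic $p$, and for a profinite group $G$ let $kG$ denote the completed group ring. An ideal $I$ of $kG$ is \emph{faithful} if $G$ embeds in $(kG/I)^\times$.

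For compact $p$-adic analytic groups, Ardakov and Brown asked whether $kG$ has any ideals beyond those built from normal subgroups and central elements, with groups of simple type as the main test case \cite[Questions G and J]{AB}. The model is Roseblade's work on polycyclic group rings \cite{roseblade}. For nilpotent $p$-valued groups, Ardakov \cite{ardakov} showed that faithful primes are generated by elements of the completed group ring of the centre. Woods \cite{woods} proved that, for nilpotent-by-finite $G$ and $p>2$, almost faithful $G$-stable primes extend from a certain open normal subgroup to primes of $kG$, and went on to prove catenarity \cite{woods-cat}. Further soluble groups are treated in \cite{jones}. For groups of Chevalley type, lower bounds on the homological height of a non-zero prime are given in \cite{AWZ,AW}.

This paper answers the corresponding question for Chevalley groups over the other non-archimedean local fields, $F=\FF_q((t))$ with $q$ a power of $p$. Here $kG$ is not noetherian and no open subgroup has a $p$-valuation, so the methods of the papers above are not available. We know of no earlier description of the primes in this setting. It turns out that there are many faithful primes, and that all of them can be listed.

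Put $\OO=\FF_q[[t]]$. Let $\bG$ be a simply connected Chevalley group scheme with irreducible root system $\Phi$, and assume throughout that
\begin{equation}\label{hyp}
p>2 \text{ in types } A_1, B_n, C_n, F_4,\qquad p>3 \text{ in type } G_2.\tag{$*$}
\end{equation}
In particular, all $p$ are allowed for $SL_n$ with $n\geq 3$. Let $Z$ be the centre of $\bG(F)$, let $G$ be an open subgroup of $\bG(\OO)$, and let
$$H=\ker\big(\bG(\OO)\to \bG(\OO/t^m)\big),\qquad m\geq 1,$$
be a congruence subgroup contained in $G$.

\begin{letterthm}
Suppose that $G\cap Z=1$. Then $kG$ is a prime ring satisfying no polynomial identity, but $kG/I$ satisfies a polynomial identity for every non-zero closed ideal $I$.
\end{letterthm}

To describe the primes, let
$$A_d=k\otimes\OO\wo\cdots\wo\OO\qquad(d\geq 0\text{ copies of $\OO$, tensored over }\FF_p).$$
Let $\iota_i:\OO\to A_d$ be the $i$th inclusion and $t_i=\iota_i(t)$. Thus $A_d$ is a finite product of power series rings in $t_1,\dots,t_d$. A \emph{datum} is a pair $(\mu,\fp)$, where $\mu=(\mu_1,\dots,\mu_d)$ is a sequence of fundamental weights and $\fp$ is a prime of $A_d$ containing none of the $t_i$. Writing $T$ for the intersection of $H$ with the split maximal torus, we have a continuous homomorphism
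$$\chi_\mu:kT\to A_d,\qquad \tau\mapsto\prod_i\iota_i(\mu_i(\tau))\quad(\tau\in T).$$

Let $\Omega$ be an algebraic closure of the fraction field of $A_d/\fp$. The $\iota_i$ induce embeddings $\varphi_i:\OO\to\Omega$. Call two embeddings \emph{equivalent} if they differ by a power of the Frobenius of $\Omega$. Choose representatives $\psi_1,\dots,\psi_s$ of the classes that occur, in such a way that $\varphi_i=\psi_{j(i)}^{p^{e_i}}$ with $e_i\geq0$. Set
$$L(\mu,\fp)=L(\lambda_1)^{\psi_1}\otimes_\Omega\dots\otimes_\Omega L(\lambda_s)^{\psi_s},\qquad \lambda_j=\sum_{j(i)=j}p^{e_i}\mu_i.$$
Here $L(\lambda)^\psi$ is the simple $\bG(\Omega)$-module of highest weight $\lambda$, pulled back along $\psi$. We will see in Lemma \ref{lem:action} that $kG$ acts on $L(\mu,\fp)$.

\begin{letterthm}
The non-zero closed prime ideals of $kH$ are exactly the annihilators of the modules $L(\mu,\fp)$. Two data $(\mu,\fp)$ and $(\mu',\fp')$ give the same ideal if and only if $\chi_\mu^{-1}(\fp)=\chi_{\mu'}^{-1}(\fp')$.
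\end{letterthm}

The empty datum gives the maximal ideal. All the other primes are faithful, although $H$ has trivial centre, and they include an infinite descending chain.

\begin{letterthm}
The closed prime ideals of $kG$ are exactly the following:
\begin{itemize}
\item[(i)] the ideals $\mathfrak{n}kG$, where $\mathfrak n$ is a maximal ideal of $k[G\cap Z]$;
\item[(ii)] the annihilators of the modules $L(\mu,\fp)\otimes_\Omega W$, where $(\mu,\fp)$ is a datum and $W$ is a simple $\Omega[G/H]$-module.
\end{itemize}
Every closed prime $Q$ of $kH$ is $G$-stable. If $G=\bG(\OO)$ and $Q\neq 0$, then $QkG$ is never prime.
\end{letterthm}

So the extension property established in \cite{woods} for nilpotent-by-finite $p$-adic groups fails here for every non-zero closed prime.

All three theorems rest on an intersection theorem. Write $H=N^-TN$ for the Iwahori decomposition, and $\fm_S$ for the augmentation ideal of $kS$.

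\begin{letterthm}
Every non-zero closed ideal of $kH$ contains a power of $\fm_N$ and a power of $\fm_{N^-}$.
\end{letterthm}

One consequence is that, when $G\cap Z=1$, every smooth $k$-representation of $\bG(F)$ with non-trivial action is a faithful $kG$-module (Corollary \ref{cor:smooth}).

To prove Theorem D, we filter $kH$ as a $(kN^-,kN)$-bimodule rather than as a ring. The graded pieces are built from power series rings, on which $T$ acts by multiplication. A non-zero ideal contains an element with a non-zero ``moment'' along any given simple root (Proposition \ref{propn:moments}). Conjugation by $kT$ removes all terms of such an element which compete with this moment (Corollary \ref{cor:pure}). A leading monomial argument then gives nilpotence along simple roots, and a commutator argument extends it to all roots. Once Theorem D is known, each proper prime factor contains highest weight vectors. Its highest weight is a polynomial character of an open subgroup of $T$, and these are classified in \S\ref{sec:characters}.

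Several ideas have counterparts elsewhere. The use of widely spaced leading monomials in Lemma \ref{lem:one root} is modelled on work of Iyudu and Sierra \cite{IS} and of Biswal and Sierra \cite{BS}, who bound the growth of proper factors of enveloping algebras of Witt and loop algebras. Twisted tensor products are familiar from Steinberg \cite{steinberg} and Borel and Tits \cite{BT}. The factorisation of multiplicative polynomial maps into ring homomorphisms appears, for abstract rings, in \cite{DTV}. Theorem B is in the spirit of Duflo's theorem \cite{duflo}, and the finiteness step in Proposition \ref{propn:PI} parallels the finite-dimensionality of the Weyl modules of Chari and Pressley \cite{CP}.

We make no claim about ideals which are not closed, about non-split groups, or about $p$-adic groups.

\section{Characters of the torus}\label{sec:characters}

\subsection{Preliminaries}

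We use standard facts on Chevalley groups and their simple modules from \cite{steinberg} and \cite[II.2]{jantzen}.

\begin{notn}
Let $\mathbf T$ and $\mathbf N$ be the split maximal torus and the positive unipotent subgroup of $\bG$. Normalise the root homomorphisms so that $u_\alpha$, $u_{-\alpha}$ and the coroot $\alpha^\vee$ come from the standard ones under a homomorphism $SL_2\to\bG$. Each element of $H$ is uniquely an ordered product of elements
$$u_\alpha(c)\ \ (\alpha<0),\qquad \alpha^\vee(1+c)\ \ (\alpha\text{ simple}),\qquad u_\alpha(c)\ \ (\alpha>0),$$
with parameters $c\in t^m\OO$, which we call its \emph{coordinates}. Multiplication in $H$ is given by power series over $\FF_p$ in the coordinates. As $H$ is a pro-$p$ group, $kH$ is local. As $Z$ has order prime to $p$, we have $H\cap Z=1$.
\end{notn}

Hypothesis (\ref{hyp}) is used only through two consequences.
\begin{itemize}
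\item[($*1$)] If $\alpha,\beta,\alpha+\beta$ are roots, the structure constant $n_{\alpha\beta}$ is non-zero modulo $p$.
\item[($*2$)] For each root $\alpha$ there is a continuous homomorphism $s_\alpha:1+t^m\OO\to T$ with $\alpha(s_\alpha(a))=a$.
\end{itemize}
For ($*2$), take $s_\alpha(a)=\alpha^\vee(a^{1/2})$ if $p$ is odd. If $p=2$, take $s_\alpha=\beta^\vee$ for a root $\beta$ with $\langle\alpha,\beta^\vee\rangle=1$.

A continuous map $f$ from a profinite group $S$ to a profinite $k$-vector space extends to a continuous linear map on $kS$, written $x\mapsto\int f\,dx$. We will use the fact that a unital algebra of locally constant $k$-valued functions which separates the points of $S$ contains all locally constant functions. We will also use Nakayama's lemma: if $S$ is pro-$p$, a profinite $kS$-module is finitely generated (respectively zero) when its coinvariants are finite (respectively zero).

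\begin{lem}\label{lem:density}
Let $\OO'$ be $\OO$ or $\FF_q[t]$, let $\Omega$ be an algebraically closed field, and let $\psi_1,\dots,\psi_s:\OO'\to\Omega$ be pairwise inequivalent embeddings. Then the image of $t^m\OO'$ in $\Omega^s$ is Zariski dense. Hence, when $\OO'=\OO$, the images of $T$, $N$ and $H$ are Zariski dense in $\mathbf T(\Omega)^s$, $\mathbf N(\Omega)^s$ and $\bG(\Omega)^s$.
\end{lem}

\begin{proof}
By Artin's theorem \cite[VI, \S12]{lang}, an additive subgroup of $\Omega^s$ which is not dense is killed by a non-zero polynomial of the form $\sum c_{ij}X_i^{p^j}$. This would give a linear relation $\sum c_{ij}\psi_i(t^m)^{p^j}\psi_i^{p^j}=0$ between pairwise distinct ring homomorphisms on $\OO'$, contrary to Dedekind's lemma. For the last assertion, apply this to each coordinate.
\end{proof}

\subsection{Polynomial characters}

\begin{defn}
For a map $f$ between abelian groups, put $(\partial_cf)(x)=f(x+c)-f(x)$. We say that $f$ is \emph{polynomial}, of degree at most $d$, if $\partial_{c_0}\cdots\partial_{c_d}f=0$ for all $c_0,\dots,c_d$. In that case $\partial_{c_1}\cdots\partial_{c_d}f$ is a constant, which is additive in each $c_i$.
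\end{defn}

In this subsection $\fa=t^j\OO$ for some $j\geq1$. We identify $k\otimes\fa^{\wo d}$ with $A_d$ as an $A_d$-module. Given $S=(1+\fa)^\ell$ and a sequence $\mu=(\mu_1,\dots,\mu_d)$ of projections $S\to1+\fa$, define $\chi_\mu:kS\to A_d$ by the formula in the introduction. When $\ell=1$ we write $\chi_d$ for $\chi_\mu$.

\begin{lem}\label{lem:polychar}
Let $\fq$ be a closed prime of $kS$. Suppose that each of the $\ell$ maps
$$f_i:\fa\to kS/\fq,\qquad c\mapsto(1,\dots,1,1+c,1,\dots,1)+\fq,$$
is polynomial. Then $\fq=\chi_\mu^{-1}(\fp)$ for some $\mu$ and some prime $\fp$ of $A_d$ containing none of the $t_i$.
\end{lem}

\begin{proof}
Let $d_i$ be the degree of $f_i$, and put $D_i(c_1,\dots,c_{d_i})=\partial_{c_1}\cdots\partial_{c_{d_i}}f_i$. For $a\in1+\fa$ we have $f_i(a-1+ac)=f_i(a-1)f_i(c)$, and so
$$D_i(ac_1,\dots,ac_{d_i})=f_i(a-1)D_i(c_1,\dots,c_{d_i}).$$
Let $d=\sum d_i$, and let $\mu$ list the $i$th projection $d_i$ times. The product of the $D_i$ extends to a continuous linear map $D:A_d\to kS/\fq$, which is non-zero because $kS/\fq$ is a domain. It satisfies $D(\chi_\mu(\theta)g)=\theta D(g)$ for $\theta\in kS$ and $g\in A_d$.

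If $\chi_\mu(\theta)\in\chi_\mu(\fq)A_d$, then $\theta D=0$, so $\theta\in\fq$. Thus $\fq$ is the contraction of its extension to $A_d$, and is therefore the contraction of a prime $\fp$. If $t_i\in\fp$, then $\iota_i(a)\equiv1$ modulo $\fp$ for all $a\in 1+\fa$, and we may omit the $i$th tensor factor.
\end{proof}

\begin{lem}\label{lem:finite}
Let $\mathfrak c$ be a closed ideal of $k(1+\fa)$ with quotient ring $\Lambda$, and write $[a]$ for the image in $\Lambda$ of $a\in1+\fa$. If $c\mapsto[1+c]$ and $c\mapsto[1+c]^{-1}$ are both polynomial, then $\Lambda$ is finite.
\end{lem}

\begin{proof}
Let $\Lambda_r$ be the closed span of all values of all $r$-fold differences of $c\mapsto[1+c]$. These are ideals, with $\Lambda_0=\Lambda$ and $\Lambda_r=0$ for large $r$. As in the previous proof, the $r$-fold difference induces a $k(1+\fa)$-linear surjection $A_r\to\Lambda_r/\Lambda_{r+1}$. So it is enough to show that $A_r/\chi_r(\mathfrak c)A_r$ is finite, that is, that each prime $\fp\supseteq\chi_r(\mathfrak c)$ contains all the $t_i$.

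Let $\fq=\chi_r^{-1}(\fp)$, and let $\varphi_i:\OO\to A_r/\fp$ be induced by $\iota_i$. Apply Lemma \ref{lem:polychar} to the image of $\fq$ under $a\mapsto a^{-1}$. In a sufficiently large field containing $A_r/\fp$, we obtain embeddings $\varphi_j'$ of $\OO$ with
$$\prod_i\varphi_i(a)\prod_j\varphi'_j(a)=1\qquad\text{for all }a\in1+\fa.$$
Omit those $\varphi_i$ which kill $t$, and collect equivalent embeddings. The left side becomes a monomial with positive exponents in inequivalent embeddings. By Lemma \ref{lem:density} it must be the empty monomial, so every $\varphi_i$ kills $t$.
\end{proof}

\section{A graded bimodule}

\textbf{Throughout this section, $R=kH$, and $I$ is a proper non-zero closed ideal of $R$.}

Theorem D is unaffected by a finite extension of $k$. So we assume in this section that $k$ contains a copy of $\FF_q$, and let $\Sigma$ be the set of embeddings $\FF_q\to k$. For $c\in\OO$ and $\sigma\in\Sigma$, define $c^\sigma\in k[[t]]$ by applying $\sigma$ to the coefficients. Then $k\otimes\OO\cong\prod_{\sigma\in\Sigma}k[[t]]$. Put $B_d=k[[t_1,\dots,t_d]]$. For $f\in B_d$, let $\Sym f$ be the sum of the images of $f$ under all $d!$ permutations of the variables.

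\subsection{The height filtration}

\begin{defn}
A \emph{letter} is an element $u_\alpha(c)-1$ with $\alpha\in\Phi$ and $c\in t^m\OO$. Its \emph{weight} is $|\hgt\alpha|$, and it is positive or negative according to the sign of $\alpha$. Let $(kN)_w$ be the closed span of the products of positive letters of total weight at least $w$, and let $\cU$ be the graded ring associated with this filtration of $kN$.

Let $R_w$ be the closed span of the elements $x^-\theta x^+$, where $\theta\in kT$, $x^-$ is a product of negative letters, $x^+$ is a product of positive letters, and the total weight is at least $w$. Put $\gr_wR=R_w/R_{w+1}$.
\end{defn}

We have $R_0=R$ and $\fm_N^w\subseteq(kN)_w$. Also $R_w\cdot(kN)_{w'}\subseteq R_{w+w'}$, and similarly on the left for $N^-$. Each $R_w$ is a $kT$-bimodule. Since $R$ is local, any given open ideal contains $R_w$ for large $w$.

For $\alpha>0$, the map $t^m\OO\to\cU_{\hgt\alpha}$ sending $c$ to the class of $u_\alpha(c)-1$ is additive and continuous. Extend it $k$-linearly. For $f\in k[[t]]$, let $X_{\alpha,\sigma}(f)$ be the image of the element of $k\otimes t^m\OO$ whose $\sigma$-component is $t^mf$ and whose other components vanish. For fixed $\alpha$ these elements commute and have $p$th power zero. Chevalley's commutator formula gives
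\begin{equation}\label{eqn:comm}
[X_{\alpha,\sigma}(f),X_{\beta,\sigma'}(g)]=\delta_{\sigma\sigma'}\,n_{\alpha\beta}\,X_{\alpha+\beta,\sigma}(t^mfg),
\end{equation}
where the right side is zero if $\alpha+\beta\notin\Phi$. We also write $X_{\alpha,\sigma}:B_d\to\cU_{d\hgt\alpha}$ for the continuous linear map sending $f_1(t_1)\cdots f_d(t_d)$ to $\prod_iX_{\alpha,\sigma}(f_i)$. It is invariant under permutations of the variables.

More generally, a \emph{type} is a sequence $\omega=((\alpha_1,\sigma_1),\dots,(\alpha_r,\sigma_r))$ in $\Phi\times\Sigma$, with the negative roots first. Its weight is $w=\sum|\hgt\alpha_i|$. Multiplying letters, with an element of $kT$ placed between the negative and the positive ones, defines in the same way a continuous linear map
$$Y_\omega:kT\wo B_r\to\gr_wR.$$
There are finitely many types of weight $w$, and $\gr_wR$ is the sum of their images.

Conjugation by $T$ extends to a continuous action of $kT$ on $R$, written $\theta*x$. It preserves $I$ and each $R_w$. Let $\chi_\omega:kT\to B_r$ be the continuous homomorphism with $\chi_\omega(\tau)=\prod_i\alpha_i(\tau)^{\sigma_i}(t_i)$ for $\tau\in T$. Then
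\begin{equation}\label{eqn:conj}
\theta*Y_\omega(\Theta)=Y_\omega(\chi_\omega(\theta)\Theta).
\end{equation}

\subsection{Moments along a simple root}

\textbf{In this subsection and the next, fix a simple root $\alpha$ and $\sigma\in\Sigma$.}

For $g\in H$, let $\xi(g)\in t^m\OO$ be the $u_\alpha$-coordinate of $g$. This is the restriction of a non-constant rational function on $\bG$. It is invariant under left multiplication by $N^-T$. Because $\alpha$ is simple, its restriction to $N$ is a homomorphism killing the other root subgroups. Define the $d$th \emph{moment} of $x\in R$ to be
$$\mathsf M_d(x)=\int\prod_{i=1}^d\xi(g)^\sigma(t_i)\,dx(g)\in B_d.$$

\begin{lem}\label{lem:subst}
Let $\Psi$ be a non-zero power series over $k$ in $t_1,\dots,t_d$ and further variables $z_{il}$, for $1\leq i\leq d$ and $1\leq l\leq n$. Then $\Psi$ remains non-zero under some substitution $z_{il}=t_i^{r_l}$ with $r_1,\dots,r_n\geq m$.
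\end{lem}

\begin{proof}
We treat one $l$ at a time. Write $\Psi=\sum_{\nu\in\mathbb N^d}\Psi_\nu z_{1l}^{\nu_1}\cdots z_{dl}^{\nu_d}$, where the $\Psi_\nu$ are series in the other variables. Let $e$ be the least $|\nu|$ with $\Psi_\nu\neq0$. Let $\rho$ be the least order of a $\Psi_\nu$ with $|\nu|=e$, and let $\Psi_{\nu,\rho}$ be the component of $\Psi_\nu$ of degree $\rho$. Substitute $z_{il}=t_i^r$ with $r>\rho$. The component of degree $re+\rho$ of the result is $\sum_{|\nu|=e}\Psi_{\nu,\rho}\,t^{r\nu}$. Different $\nu$ contribute different monomials, so this is non-zero.
\end{proof}

\begin{propn}\label{propn:moments}
There are $y\in I$ and $d\geq1$ with $\mathsf M_d(y)\neq0$.
\end{propn}

\begin{proof}
Suppose not. Note that $\mathsf M_0$ also kills $I$, as $I$ is proper. Take $x\in I$. For $h,h'\in H$, expand
$$\xi(hgh')=\sum_\nu\xi_\nu(g)z^\nu,$$
where $z$ is the vector of coordinates of $(h,h')$ and each $\xi_\nu:H\to\OO$ is continuous. Then $\mathsf M_d(hxh')$ is the value at $(z^\sigma(t_1),\dots,z^\sigma(t_d))$ of a power series over $B_d$ whose coefficients are
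$$\int\prod_{i=1}^d\xi_{\nu_i}(g)^\sigma(t_i)\,dx(g).$$
By Lemma \ref{lem:subst}, these all vanish. So $x$ kills the unital algebra of locally constant functions generated by the $t$-coefficients of the $\xi_\nu(g)^\sigma$. If the $\xi_\nu$ separate the points of $H$, it follows that $x=0$. This gives $I=0$, a contradiction.

Suppose then that $\xi_\nu(g)=\xi_\nu(g')$ for all $\nu$, so that $\xi(hgh')=\xi(hg'h')$ for all $h,h'\in H$. Consider the stabiliser in $\bG(\overline F)$ of the rational function $\xi$ under right translation. It is a proper closed subgroup. Since $H$ is Zariski dense, it contains the $H$-conjugates of $g^{-1}g'$, and hence all its conjugates. But every proper normal subgroup of $\bG(\overline F)$ is central. So $g^{-1}g'\in H\cap Z=1$.
\end{proof}

\subsection{Isolating a leading term}

Let $\omega_d$ be the type consisting of $d$ copies of $(\alpha,\sigma)$.

\begin{lem}\label{lem:separate}
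If $\omega\neq\omega_d$ is a type of weight at most $d$, then $\ker\chi_\omega\not\subseteq\ker\chi_{\omega_d}$.
\end{lem}

\begin{proof}
Suppose that the inclusion holds, and write $\omega=((\alpha_i,\sigma_i))_{1\leq i\leq r}$, so that $r\leq d$. Let $T_0$ be the abstract subgroup of $T$ generated by the elements $\beta^\vee(a)$, for $\beta$ simple and $a\in1+t^m\FF_q[t]$. Let $C$ and $C'$ be the images of the ordinary group ring $k[T_0]$ under $\chi_\omega$ and $\chi_{\omega_d}$. By assumption there is a surjection of domains $C\to C'$.

Since $C\subseteq k(t_1,\dots,t_r)$, its transcendence degree is at most $r$. On the other hand, $C'$ contains $\prod_i(1+t_i^n)^2$ for all $n\geq m$. The lowest term of $\prod_i(1+t_i^n)-1$ is the power sum $\sum_it_i^n$. Any $d$ power sums of distinct degrees prime to $p$ have non-zero Jacobian, so they are algebraically independent. Hence $C'$ has transcendence degree $d$. It follows that $r=d$, and that $C\to C'$ is an isomorphism.

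Extend this isomorphism to a $k$-embedding $\eta$ of $k(t_1,\dots,t_d)$ into its algebraic closure. Define embeddings of $\FF_q(t)$ by $\varphi_i(c)=\eta(c^{\sigma_i}(t_i))$ and $\psi_i(c)=c^\sigma(t_i)$. Then
$$\prod_{i=1}^d\varphi_i(\alpha_i(\tau))=\prod_{i=1}^d\psi_i(\alpha(\tau))\qquad\text{for all }\tau\in T_0.$$
By Lemma \ref{lem:density}, this equality holds separately for each equivalence class of embeddings. The $\psi_i$ are pairwise inequivalent, so each is equivalent to exactly one of the $\varphi_i$. After renumbering, $\varphi_i=\psi_i^{p^{e_i}}$ and $p^{e_i}\alpha_i=\alpha$ for some $e_i\in\mathbb Z$. As $\Phi$ is reduced, $e_i=0$. Thus $\alpha_i=\alpha$ and $\sigma_i=\sigma$ for all $i$, so $\omega=\omega_d$.
\end{proof}

Write $\varepsilon:kT\wo B_d\to B_d$ for the map induced by the augmentation of $kT$.

\begin{cor}\label{cor:pure}
For some $d\geq1$, there is an element of $I\cap R_d$ whose class in $\gr_dR$ has the form $Y_{\omega_d}(\Theta)$, with $\Sym\varepsilon(\Theta)\neq0$.
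\end{cor}

\begin{proof}
Take $y$ and $d$ as in Proposition \ref{propn:moments}. Since $\ker\chi_{\omega_d}$ is prime, Lemma \ref{lem:separate} gives $\theta\in kT$ with $\chi_{\omega_d}(\theta)\neq0$ and $\chi_\omega(\theta)=0$ for all other types of weight at most $d$. By (\ref{eqn:conj}), $\theta$ kills $\gr_wR$ for $w<d$, and maps $\gr_dR$ into the image of $Y_{\omega_d}$. So $y'=\theta^{d+1}*y$ lies in $I\cap R_d$ and has class $Y_{\omega_d}(\Theta)$ for some $\Theta$. As $\xi(\tau g\tau^{-1})=\alpha(\tau)\xi(g)$, we have
$$\mathsf M_d(y')=\chi_{\omega_d}(\theta)^{d+1}\,\mathsf M_d(y)\neq0.$$

Now $\mathsf M_d$ kills $\fm_{N^-T}R$. It also kills any product of positive letters involving a root other than $\alpha$. On $\prod_{j=1}^r(u_\alpha(c_j)-1)$, its value is the difference $\partial_{c_1}\cdots\partial_{c_r}$, at $0$, of the function $c\mapsto\prod_ic^\sigma(t_i)$. This is zero for $r>d$, and is $\Sym\prod_ic_i^\sigma(t_i)$ for $r=d$. Hence $\mathsf M_d$ kills $R_{d+1}$, and $\mathsf M_d(y')=(t_1\cdots t_d)^m\Sym\varepsilon(\Theta)$.
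\end{proof}

\subsection{The intersection theorem}

In the next two lemmas, $M$ is a graded right $\cU$-module with profinite components and continuous action, and $v\in M_0$. For $\alpha>0$, we say that $(\alpha,\sigma)$ is \emph{nilpotent on $v$} if $vX_{\alpha,\sigma}(B_e)=0$ for some $e$.

\begin{lem}\label{lem:one root}
Let $f\in B_d$ satisfy $\Sym f\neq0$, and suppose that
$$vX_{\alpha,\sigma}\big(a(t_1)\cdots a(t_d)f\big)=0\qquad\text{for all }a\in1+t^m\FF_p[t].$$
Then $(\alpha,\sigma)$ is nilpotent on $v$.
\end{lem}

\begin{proof}
Write $X=X_{\alpha,\sigma}$ and $x_j=X(t^j)$. The $x_j$ commute, and $x_j^p=0$. A formal monomial $x_{j_1}\cdots x_{j_e}$ has \emph{length} $e$ and \emph{degree} $\sum j_i$. Order the monomials of a given length by increasing degree. Of two with the same degree, the earlier is the one with the larger exponent of $x_j$, for the least $j$ at which their exponents differ. This order is compatible with multiplication.

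The products $a(t_1)\cdots a(t_d)$ span a subalgebra of $B_d$. For $n\geq m$, it contains $\pi_n=\prod_l(1+t_l^n)-1$, which is $\sum_lt_l^n$ plus terms of degree at least $2n$. Given integers $m\leq b_1<\dots<b_d$, it therefore contains
$$g=\det(\pi_{b_i+j-1})_{i,j}=\Delta\cdot\det(t_l^{b_i})_{i,l}+(\text{terms of degree}\geq|b|+b_1),$$
where $\Delta=\det(t_l^{j-1})_{l,j}$. Since $X$ is symmetric and $\Delta$ is alternating,
$$X\big(f\Delta\det(t_l^{b_i})\big)=X\big(t^b\Delta\Sym f\big).$$
Let $h\neq0$ be the lowest homogeneous component of $\Delta\Sym f$, of degree $\rho$ say. If $b_1>\rho$, the relation $vX(fg)=0$ shows that $vX(t^bh)$ lies in the closed span of the elements $vx$, where $x$ is a monomial of length $d$ and degree greater than $|b|+\rho$.

Suppose also that $b_{i+1}-b_i>\rho$ for all $i$. For each exponent $\nu$ occurring in $h$, the sequence $b+\nu$ is strictly increasing. So the monomials $x_{b_1+\nu_1}\cdots x_{b_d+\nu_d}$ in $X(t^bh)$ are distinct. The earliest of them comes from the lexicographically least $\nu$, which does not depend on $b$.

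We conclude that, whenever $j_1>2\rho+m$ and $j_{i+1}-j_i>2\rho$ for all $i$, the element $vx_{j_1}\cdots x_{j_d}$ lies in the closed span of the elements $vx$ with $x$ later than $x_{j_1}\cdots x_{j_d}$. If $e$ is large, every monomial of length $e$ is divisible either by some $x_j^p$ or by a monomial of this widely spaced kind. So for every monomial $x$ of length $e$, the element $vx$ lies in the closed span of the $vx'$ with $x'$ later than $x$. There are finitely many monomials of length $e$ in each degree. Hence, for every $n$, $vx$ lies in the closed span of the $vx'$ with $x'$ of degree at least $n$. By continuity these spans have intersection zero, so $vX(B_e)=0$.
\end{proof}

\begin{lem}\label{lem:all roots}
Suppose that $M=v\cU$, and that $(\alpha,\sigma)$ is nilpotent on $v$ for all simple $\alpha$ and all $\sigma$. Then $M_w=0$ for large $w$.
\end{lem}

\begin{proof}
We first show, by induction on height, that $(\gamma,\sigma)$ is nilpotent on $v$ for each $\gamma>0$. Write $\gamma=\alpha+\beta$ with $\alpha,\beta>0$, and choose $e\geq 1$ with $vX_{\alpha,\sigma}(B_e)=vX_{\beta,\sigma}(B_e)=0$. Put $r=2e$.

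Take $r$ copies of $X_{\alpha,\sigma}$, labelled by variables $y_1,\dots,y_r$, and $r$ copies of $X_{\beta,\sigma}$, labelled by $z_1,\dots,z_r$. Multiplying these $2r$ factors in any chosen order gives a continuous linear map $k[[y_1,\dots,y_r,z_1,\dots,z_r]]\to\cU_{r\hgt\gamma}$. Apply it to a series $\Psi$ divisible by $\prod_{i\neq j}(y_i-z_j)$. By (\ref{eqn:comm}), exchanging adjacent factors labelled $y_i$ and $z_j$ changes the result by a linear function of $\Psi|_{y_i=z_j}$, which is zero when $i\neq j$. So the result depends only on which of $y_i$ and $z_i$ comes first, for each $i$.

For each of these $2^r$ choices, at least $e$ of the pairs begin with the same root. We may move their first members to the far left, and so the result kills $v$. But the alternating sum of the $2^r$ results is a product of $r$ commutators, namely
$$n_{\alpha\beta}^r\,X_{\gamma,\sigma}\big((t_1\cdots t_r)^m\,\Psi|_{y_i=z_i=t_i}\big).$$
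By ($*1$), it follows that $vX_{\gamma,\sigma}(\delta B_r)=0$, where $\delta=(t_1\cdots t_r)^m\prod_{i\neq j}(t_i-t_j)$. As $\delta$ is symmetric, Lemma \ref{lem:one root} applies with $f=\delta\, t_1t_2^2\cdots t_r^r$. This completes the induction.

Now choose one $e$ which works for all $(\gamma,\sigma)$. In a product of at least $e|\Phi||\Sigma|$ elements $X_{\gamma,\sigma}(f)$, with $f\in k[[t]]$, some pair $(\gamma,\sigma)$ occurs $e$ times. By (\ref{eqn:comm}), those factors can be moved to the left modulo products with fewer factors. So $M$ is topologically spanned by $v$ times products of boundedly many factors, and these have bounded weight.
\end{proof}

\begin{propn}\label{propn:intersection}
$R_w\subseteq I$ for large $w$.
\end{propn}

\begin{proof}
Let $\widetilde M_w$ be the closure of the image of $kT\cdot(kN)_w$ in $R/(I+R_{w+1})$. Then $\bigoplus_w\widetilde M_w$ is a graded $(kT,\cU)$-bimodule. Let $M_w$ be the coinvariants of $\widetilde M_w$ under left multiplication by $T$. Then $M=\bigoplus_w M_w$ equals $v\cU$, where $v$ is the class of $1$.

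Fix a simple root $\alpha$ and $\sigma\in\Sigma$. Take $\Theta$ as in Corollary \ref{cor:pure}, and put $f=\varepsilon(\Theta)$. For $a\in1+t^m\FF_p[t]$, conjugation by $s_\alpha(a)$ shows that $Y_{\omega_d}(a(t_1)\cdots a(t_d)\Theta)$ is the class of an element of $I$. So its image in $M$ is zero; that is, $vX_{\alpha,\sigma}(a(t_1)\cdots a(t_d)f)=0$.

By Lemmas \ref{lem:one root} and \ref{lem:all roots}, there is $w_0$ such that $M_w=0$ for $w\geq w_0$. By Nakayama's lemma, $\widetilde M_w=0$ as well. Thus $(kN)_w\subseteq I+R_{w+1}$ for $w\geq w_0$.

The transpose anti-automorphism of $H$ fixes $T$ and exchanges opposite root subgroups, so it preserves each $R_w$. Applying the above to the transpose of $I$, and enlarging $w_0$, we obtain the same statement for $N^-$. Now if $x^-\theta x^+$ has weight $w\geq2w_0$, then $x^-$ or $x^+$ has weight at least $w_0$, and so $x^-\theta x^+\in I+R_{w+1}$. Hence $R_{2w_0}\subseteq\bigcap_w(I+R_w)=I$.
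\end{proof}

\textit{Proof of Theorem D.} Apply Proposition \ref{propn:intersection}, noting that $R_w$ contains $\fm_N^w$ and $\fm_{N^-}^w$.\qed

\section{The prime spectrum}

From now on $k$ is again an arbitrary finite field of characteristic $p$. We continue to write $R=kH$.

\subsection{Highest weights of prime ideals}

\begin{lem}\label{lem:action}
Let $L=L(\mu,\fp)$. The action of $G$ on $L$ extends naturally to $kG$, and the image of $H$ spans $\End_\Omega L$ over $\Omega$. In particular, the annihilators of $L$ in $kH$ and in $kG$ are prime.
\end{lem}

\begin{proof}
Let $V$ be the tensor product of $A_d$ with the $\FF_p$-forms of $L(\mu_1),\dots,L(\mu_d)$, where $G$ acts on the $i$th of these through $\iota_i$. This action is continuous, so it extends to $kG$. The $A_d$-span of $G$ in $\End_{A_d}V$ is finitely generated, hence closed, and so contains the image of $kG$. Therefore $kG$ preserves every $G$-stable $\Omega$-subspace of $V\otimes_{A_d}\Omega$.

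Now $G$ acts on $V\otimes_{A_d}\Omega$ through a rational representation of $\bG(\Omega)^s$. The highest weight $(\lambda_1,\dots,\lambda_s)$ occurs once, and $L$ is the corresponding composition factor. So $kG$ acts on $L$. By Lemma \ref{lem:density}, $H$ acts irreducibly on $L$, and so its image spans $\End_\Omega L$. Finally, a subring which spans a simple algebra over its centre is prime.
\end{proof}

\begin{defn}
Let $\pr:R\to kT$ be the continuous linear map sending $n^-\tau n\in N^-TN$ to $\tau$. For a closed ideal $\fq$ of $kT$, define the closed ideal
$$P(\fq)=\{x\in R:\pr(RxR)\subseteq\fq\}.$$
Conversely, for a non-zero closed prime $P$ of $R$, put
$$E_P=\{v\in R/P:\fm_Nv=0=v\fm_{N^-}\},\qquad\fq(P)=\{\theta\in kT:E_P\,\theta\,E_P=0\}.$$
\end{defn}

\begin{propn}\label{propn:highest weight}
Let $P$ be a non-zero closed prime of $R$. Then $P=P(\fq(P))$, and $\fq(P)=\chi_\mu^{-1}(\fp)$ for some datum $(\mu,\fp)$.
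\end{propn}

\begin{proof}
Write $E=E_P$ and $\fq=\fq(P)$. By Theorem D, $\fm_N$ and $\fm_{N^-}$ are nilpotent modulo $P$, so $E\neq0$. Also $E$ is a $kT$-bimodule, so $\fq$ is a closed ideal. For $v,v'\in E$ and $x\in R$ we have
$$vxv'=v\pr(x)v',$$
as we see by taking $x\in H$. Since $P$ is prime, $x\in P$ if and only if $ERxRE=0$. This says that $P=P(\fq)$, and in particular $\fq$ is proper. If $\theta\theta'\in\fq$, then
$$(E\theta)R(\theta'E)=E\theta\,kT\,\theta'E=0,$$
so $E\theta=0$ or $\theta'E=0$. Hence $\fq$ is prime.

Let $\alpha$ be simple. By Theorem D, the map $c\mapsto u_\alpha(c)u_{-\alpha}(t^m)$ on $t^m\OO$ is polynomial modulo $P$. A calculation in $SL_2$ gives
$$\pr\big(u_\alpha(c)u_{-\alpha}(t^m)\big)=\alpha^\vee(1+t^mc).$$
As $\pr(P)\subseteq\fq$, the map $c\mapsto\alpha^\vee(1+c)$ on $\fa=t^{2m}\OO$ is polynomial modulo $\fq$.

Let $S=\prod_{\alpha\text{ simple}}\alpha^\vee(1+\fa)$. Its projections to $1+\fa$ are the fundamental weights. By Lemma \ref{lem:polychar}, there is a datum $(\mu,\fp)$ such that $\fq$ and $\chi_\mu^{-1}(\fp)$ have the same intersection with $kS$. Since $\theta^p\in kS$ for every $\theta\in kT$, these two primes are equal.
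\end{proof}

\begin{propn}\label{propn:annihilator}
Let $(\mu,\fp)$ be a datum, $\fq=\chi_\mu^{-1}(\fp)$ and $P=\Ann_RL(\mu,\fp)$. Then $P=P(\fq)$, this is a non-zero closed prime, and $\fq(P)=\fq$.
\end{propn}

\begin{proof}
Let $e\in L=L(\mu,\fp)$ be a highest weight vector, and let $e^*$ be the linear form with $e^*(e)=1$ which kills the other weight spaces. For $x\in R$, the scalar $e^*(xe)$ is the image in $\Omega$ of $\chi_\mu(\pr x)$. Indeed, the corresponding identity in the module $V$ of Lemma \ref{lem:action} is clear for $x\in H$, and extends by continuity.

As $R$ spans $\End_\Omega L$, we have $x\in P$ if and only if $e^*(RxRe)=0$. So $P=P(\fq)$. This is closed, because every ideal of $A_d$ is closed. It is non-zero, because a root subgroup acts unipotently on $L$, whereas the augmentation ideal of an infinite elementary abelian $p$-group is not nilpotent.

By Lemma \ref{lem:density}, $L^N=\Omega e$. So the elements of $E_P\subseteq\End_\Omega L$ have image in $\Omega e$, and $\theta\in kT$ acts on the left of $E_P$ by the scalar $\chi_\mu(\theta)+\fp$. Since $\fq(P)$ is proper, $E_PE_P\neq0$, and it follows that $\fq(P)=\fq$.
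\end{proof}

\textit{Proof of Theorem B.} Combine Propositions \ref{propn:highest weight} and \ref{propn:annihilator}.\qed

\begin{rk}
If $d\geq1$, then $L(\mu,\fp)$ is a non-trivial representation of $\bG(F)$. Its kernel lies in $Z$, so its annihilator in $kH$ is faithful.
\end{rk}

\subsection{Extending prime ideals from $H$}

The ring $kG$ is a crossed product $kH*(G/H)$. We need the following results of Lorenz and Passman \cite{LP}, \cite[\S\S14, 16]{passman} on a prime ideal $P$ of a crossed product $C*\Gamma$, where $C$ is any ring and $\Gamma$ is finite.
\begin{itemize}
\item[(a)] $P\cap C$ is the intersection of the $\Gamma$-conjugates of a prime of $C$.
\item[(b)] If $J$ is an ideal with $J\supsetneq P$, then $J\cap C\supsetneq P\cap C$.
\item[(c)] If $C$ is prime, then $P\cap C=0$ if and only if $P$ is a minimal prime.
\end{itemize}

\begin{notn}
Fix a finite field $k'$ which contains $k$ and $\FF_q$ and splits $G/H$. Fix also a fundamental weight $\varpi$, and put $n=\dim L(\varpi)$. Let $L_d=L((\varpi,\dots,\varpi),\fp_d)$, where $\fp_d$ is the kernel of the natural map $A_d\to k'[[t_1,\dots,t_d]]$. The $d$ embeddings are inequivalent, so $L_d$ is a tensor product of $d$ twists of $L(\varpi)$, and has dimension $n^d$.
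\end{notn}

\begin{rk}
Setting $t_d=0$ shows that $\Ann_{kH}L_d\subseteq\Ann_{kH}L_{d-1}$. The two factor rings have different PI degrees, so these ideals form an infinite descending chain of primes.
\end{rk}

\begin{propn}\label{propn:minimal}
The minimal primes of $kG$ are the ideals $\mathfrak nkG$, where $\mathfrak n$ is a maximal ideal of $k[G\cap Z]$. In particular, $kG$ is prime if $G\cap Z=1$.
\end{propn}

\begin{proof}
As $k[G\cap Z]$ is semisimple and central, it is enough to show that each $\mathfrak nkG$ is prime. Let $\zeta:G\cap Z\to k'^\times$ be a character whose linear extension has kernel $\mathfrak n$. Since $G\cap Z$ embeds in the centre of $G/H$, there is a simple $k'[G/H]$-module $W$ on which it acts by $\zeta$. Let $P_d$ be the annihilator in $kG$ of $L_d\otimes W$. This module is absolutely simple, because $H$ is absolutely irreducible on $L_d$ and trivial on $W$. So $P_d$ is prime.

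Consider the functions $G\to k'$ given by the $t$-coefficients of the matrix entries of $G$ on $L(\varpi)$. Let $\mathcal C_d$ be the span of all products of $d$ of them. Then $x\in P_d$ if and only if $x$ kills every product of an element of $\mathcal C_d$ with a matrix entry of $W$. The determinant shows that $1\in\mathcal C_n$. Hence $\mathcal C_n\subseteq\mathcal C_{2n}\subseteq\cdots$ and $P_n\supseteq P_{2n}\supseteq\cdots$.

The union $\mathcal C=\bigcup_j\mathcal C_{jn}$ is a unital algebra of functions on $G/(G\cap Z)$. If it does not separate $g$ and $g'$, then $g^{-1}g'$ acts on $L(\varpi)$ by a scalar, so is central. Thus $\mathcal C$ contains all locally constant functions on $G/(G\cap Z)$. The matrix entries of $W$ have no common zero. So they generate, over $\mathcal C$, all locally constant functions on $G$ which transform by $\zeta$ under $G\cap Z$. An element of $kG$ kills all of these exactly when it lies in $\mathfrak nkG$. Therefore $\mathfrak nkG=\bigcap_jP_{jn}$, and the intersection of a chain of primes is prime.
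\end{proof}

\begin{propn}\label{propn:extension}
Let $L=L(\mu,\fp)$ and $Q=\Ann_{kH}L$. Then $Q$ is $G$-stable. The primes $P$ of $kG$ with $P\cap kH=Q$ are the ideals $P_W=\Ann_{kG}(L\otimes_\Omega W)$, for $W$ a simple $\Omega[G/H]$-module, and they are closed. If some such $W$ has dimension greater than $1$, then $QkG$ is not prime.
\end{propn}

\begin{proof}
As $G$ acts on $L$, the ideal $Q$ is $G$-stable. The diagonal map
$$kG\to\End_\Omega L\otimes_\Omega\Omega[G/H]$$
has kernel $QkG$, and its image spans the target by Lemma \ref{lem:action}. So each $P_W$ is a prime with $P_W\cap kH=Q$. Since the target is finite-dimensional, some product of the $P_W$ lies in $QkG$. As $QkG$ is closed, so does the corresponding product of their closures $\overline{P_W}$.

Hence any prime $P$ with $P\cap kH=Q$ contains some $\overline{P_W}$. By (b), $P=\overline{P_W}=P_W$. If $QkG$ is prime, then (b) shows that all the $P_W$ are equal to it. But $kG/P_W$ has PI degree $\dim L\cdot\dim W$, so every $W$ then has dimension $1$.
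\end{proof}

\textit{Proof of Theorem C.} The listed ideals are closed primes by Propositions \ref{propn:minimal} and \ref{propn:extension}. Conversely, let $P$ be a closed prime of $kG$ which is not minimal. Since $kH$ is prime, (c) shows that $Q=P\cap kH$ is non-zero. By (a), $Q=\bigcap_gQ_0^g$ for some prime $Q_0$ of $kH$.

The product of the closures of the finitely many $Q_0^g$ lies in $Q$, so $Q_0$ contains one of these closures. Conjugates in a finite orbit are equal if they are comparable, so $Q_0$ is closed. By Theorem B, $Q_0=\Ann_{kH}L(\mu,\fp)$ for some datum. Hence $Q_0$ is $G$-stable and $Q=Q_0$, and Proposition \ref{propn:extension} shows that $P$ is of type (ii).

The remaining assertions also follow from Theorem B and Proposition \ref{propn:extension}, because $\bG(\FF_q)$ has a simple module of dimension greater than $1$.\qed

\subsection{Polynomial identities}

\begin{propn}\label{propn:PI}
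If $I$ is a non-zero closed ideal of $R$, then $R/I$ satisfies a polynomial identity.
\end{propn}

\begin{proof}
Put $C=R/I$ and $M=C/\overline{C\fm_N}$. This is a $(C,kT)$-bimodule. Let $M'$ be its module of coinvariants for the right action of $T$. It is generated by a vector $v$ which is fixed by $TN$. We claim that $M'$ is finite.

Let $\alpha>0$, and put $v_c=u_{-\alpha}(c)v$ for $c\in t^m\OO$. Write $s=s_{-\alpha}$. Then $s(a)v_c=v_{ac}$, and a calculation in $SL_2$ gives $u_\alpha(b)v_c=v_{c/(1+bc)}$. Take $c=t^m$ and $\fa=t^{2m}\OO$. For $a\in1+\fa$ we obtain
$$s(a)v_c=u_{-\alpha}(ac)v,\qquad s(a)^{-1}v_c=u_\alpha\big((a-1)/c\big)v_c.$$
By Theorem D, both are polynomial functions of $a-1$. Lemma \ref{lem:finite}, applied to the annihilator of $v_c$ in $k(1+\fa)$, shows that $s(a)$ fixes $v_c$ for all $a$ near $1$. Equivalently, $u_{-\alpha}((a-1)c)$ fixes $v$ for all $a$ near $1$. As this holds for each $\alpha>0$, the stabiliser of $v$ in $H$ is open. The claim follows.

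By Nakayama's lemma, $M$ is a finitely generated module over the commutative ring $kT$. So $\End_{kT}M$ is a quotient of a subring of a matrix ring over $kT$, and is PI. Hence $C/J$ is PI, where $J=\Ann_CM$. Now $J$ is a two-sided ideal contained in $\overline{C\fm_N}$, so by induction $J^w\subseteq\overline{C\fm_N^w}$ for all $w$. By Theorem D, $J$ is nilpotent. Therefore $C$ is PI.
\end{proof}

\textit{Proof of Theorem A.} By Proposition \ref{propn:minimal}, $kG$ is prime. A multilinear identity of $kG$ would hold in $\End_\Omega L_d$ for every $d$, so $kG$ is not PI. Let $I$ be a non-zero closed ideal. By (b), $J=I\cap kH$ is non-zero, so $kH/J$ is PI by Proposition \ref{propn:PI}. The ring $kG/JkG$ is free of finite rank over $kH/J$, so it embeds in a matrix ring over $kH/J$ and is PI. Hence so is its quotient $kG/I$.\qed

We end with the application to representations mentioned in the introduction.

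\begin{cor}\label{cor:smooth}
Suppose that $G\cap Z=1$. If $\pi$ is a smooth representation of $\bG(F)$ over $k$ with non-trivial action, then $\pi$ is a faithful $kG$-module.
\end{cor}

\begin{proof}
The annihilator of $\pi$ is closed. If it is non-zero, then it contains some $\fm_N^w$, by Proposition \ref{propn:minimal}, (b) and Theorem D. Every finite subset of $\mathbf N(F)$ is conjugate into $N$ under $\mathbf T(F)$. So $\pi$ is killed by all products of $w$ elements $u-1$ with $u\in\mathbf N(F)$.

The group $SL_2(F)$ is generated by its upper unitriangular subgroup together with any non-trivial lower unitriangular element. Hence a smooth vector fixed by $\mathbf N(F)$ is fixed by all root subgroups, and so by $\bG(F)$. By induction on $w$, $\pi$ has a finite filtration whose factors are trivial representations. As $\bG(F)$ is perfect, it acts trivially on $\pi$, a contradiction.
\end{proof}

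\end{document}
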